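\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\A{\mathbb A}
\def\C{\mathbb C}
\def\G{\mathbb G}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\lcm}{lcm}

\title[Torsion orders and tame symbols]{Torsion orders, tame symbols,\\ and hypersurfaces of arbitrary dimension}
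\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the torsion order of a very general hypersurface of fixed degree $d$ and arbitrary dimension.
We show that it is divisible by every positive integer $m \le d/2$.
The characteristic of the base field is arbitrary and may divide $m$,
and the projective space may be replaced by any smooth projective variety of dimension at least three.
In particular, the degrees of unirational parameterizations of very general hypersurfaces grow at least exponentially with $d$.
For complete intersections of large dimension we prove a bound in which the contributions of the equations multiply.
\end{abstract}

\maketitle

\section{Introduction}

Let $\kk$ be an algebraically closed field and $X$ a smooth projective variety over $\kk$.
The {\sf torsion order} $\Tor(X)$ is the least positive integer $e$ for which there is a relation
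\begin{equation}\label{eq:diagonal}
e[\Delta_X] = \alpha \times [X] + W
\end{equation}
in the Chow group of $X \times X$, where $\alpha$ is a zero-cycle and $W$ is supported on $X \times D$ for a closed subset~$D \subsetneq X$.
If there is no such relation, we put $\Tor(X) = \infty$ and regard it as divisible by all integers.

This number, studied systematically by Chatzistamatiou and Levine in~\cite{CL}, measures how far $X$ is from being rational.
It equals $1$ if $X$ is stably rational or retract rational, and it divides the degree of every dominant rational map $\P^{\dim X} \dashrightarrow X$, see~\cite{CL,Sch21}.

\subsection{Torsion orders of hypersurfaces}

By an argument of Roitman, a smooth Fano hypersurface of degree $d$ has torsion order dividing $d!$,
and a smooth Fano complete intersection of multidegree $(d_1,\dots,d_r)$ has torsion order dividing $d_1! \cdots d_r!$, see~\cite{Roi,CL}.
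These upper bounds do not involve the dimension, and one would like to have lower bounds of the same kind.

\begin{question}\label{question:main}
Fix a degree $d$. Which integers divide the torsion order of a very general hypersurface~$X \subset \P^{n+1}$ of degree $d$ for all $n$?
\end{question}

Let us recall the results that bear on this question.

\begin{example}\label{example:log}
Building on work of Koll\'ar and Totaro, Chatzistamatiou and Levine found lower bounds for $d$ greater than roughly $2n/3$.
Schreieder~\cite{Sch21} proved that the torsion order of a very general Fano hypersurface of degree $d \ge 4$ is divisible by every
\begin{equation*}
m \le d - \log_2 n
\end{equation*}
that is invertible in $\kk$.
This was improved by Lange and Schreieder~\cite{LS} and extended to complete intersections by Lange and Zhang~\cite{LZ}.
For a fixed degree, each of these bounds becomes empty when $n$ is large.
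\end{example}

\begin{example}\label{example:two}
The dependence on $n$ was recently removed from the inequality $\Tor(X) \ne 1$.
Hotchkiss~\cite{Hot} did this for $d \ge 5$.
B\"ohning, Graf von Bothmer, Pirutka, and Zhang~\cite{BBPZ} proved that very general quartics of all dimensions have even torsion order in characteristic different from~$2$.
Liang and Xu~\cite{LX} extended the nonexistence of a decomposition of the diagonal to all characteristics and to complete intersections in products of projective spaces.
\end{example}

\subsection{Bounds in all dimensions}

Let $Y \subset \P^M$ be a smooth projective variety.
We call an intersection of $Y$ with hypersurfaces {\sf very general} if the coefficients of their equations are algebraically independent over a field of definition of $Y \subset \P^M$.
We also put
\begin{equation*}
\lambda(k) = \lcm(1,2,\dots,k).
\end{equation*}
Our main result is the following.

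\begin{theorem}\label{theorem:main}
Let $\kk$ be an algebraically closed field of any characteristic, and $Y \subset \P^M$ a smooth projective variety of dimension at least~$3$.
Let $X$ be the intersection of $Y$ with a very general hypersurface of degree $d \ge 4$.
Then $\Tor(X)$ is divisible by every positive integer $m \le d/2$, hence by~$\lambda(\lfloor d/2 \rfloor)$.
\end{theorem}

The integer $m$ need not be invertible in $\kk$.
For instance, in characteristic $p$ the torsion order of a very general hypersurface of degree at least $2p$ is divisible by $p$.
The case $m = 2$ shows that a very general quartic section of any smooth projective variety of dimension at least~$3$ is not retract rational.

The condition $d \ge 2m$ cannot be replaced by $d \ge 2m - 1$ for all $m$, since cubic surfaces are rational.
We do not determine the torsion order exactly; in particular, we do not decide Question~\ref{question:main} for primes between $d/2$ and $d$.

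Smooth complex hypersurfaces of degree $d$ are unirational when their dimension is large enough~\cite{HMP,BR}.
This happens far outside the range of Example~\ref{example:log}, whereas Theorem~\ref{theorem:main} still applies.

\begin{corollary}
Let $X \subset \P^{n+1}$ be a very general hypersurface of degree $d \ge 4$ and dimension $n \ge 2$.
The degree of every dominant rational map $\P^n \dashrightarrow X$ is divisible by $\lambda(\lfloor d/2 \rfloor)$.
\end{corollary}

By the prime number theorem, $\log \lambda(\lfloor d/2 \rfloor)$ is asymptotic to $d/2$.

Theorem~\ref{theorem:main} applies to complete intersections one equation at a time.
At the cost of two units in each degree, we can use all the equations together.

\begin{theorem}\label{theorem:product}
Let $\kk$ be an algebraically closed field, and $Y \subset \P^M$ a smooth projective variety of dimension at least $4r^2 + 9r$.
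Let $X$ be a very general intersection of $Y$ with hypersurfaces of degrees~$d_1,\dots,d_r \ge 4$.
Then $\Tor(X)$ is divisible by
\begin{equation*}
\prod_{a=1}^r \lambda(\lfloor d_a/2 \rfloor - 1).
\end{equation*}
\end{theorem}

The proofs produce conditions on the equations that are open in a non-archimedean topology, so we also get examples over small fields.

\begin{theorem}\label{theorem:global}
For all $d \ge 4$ and $n \ge 2$, over every global field there is a smooth hypersurface of degree~$d$ and dimension $n$
whose torsion order over the algebraic closure is divisible by $\lambda(\lfloor d/2 \rfloor)$.
\end{theorem}

\subsection{Valuations and zero-cycles}

On a proper real variety, the parity of the number of points of a zero-cycle on a given connected component of the real locus depends only on its rational equivalence class~\cite{CTI}.
We use a similar count over fields with a valuation of high rank.
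Given functions $z_1,\dots,z_s$, we assign to a point the exterior product of their valuations at this point.
Suppose there are two nested boxes such that this product is divisible by $m$ at all points lying between them.
Then the points of the inner box, counted with suitable weights, give an invariant of zero-cycles modulo $m$.
We prove this in Section~\ref{section:cycles} by applying the reciprocity law to a Milnor symbol with one additional entry for each face of the box.
The invariant is a relative of Merkurjev's pairing between zero-cycles and unramified classes~\cite{Mer}.
It requires no resolutions, alterations, or roots of unity, which is why the characteristic plays no role.

In Section~\ref{section:equations} we write down equations with the required property.
They are close to diagonal forms of degree $m$ whose coefficients are distinct squarefree monomials in the $z_i$, that is, to subforms of the Fermat--Pfister forms of~\cite{Sch21}.
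As in~\cite{Sch19,Sch21}, one further term makes the form isotropic in a bounded region only.
The degree of this term is kept small by auxiliary variables, an idea that appears in different forms in~\cite{Hot} and~\cite{BBPZ}.
To reach degree $2m$ we adapt a device of~\cite[Section~4]{BBPZ}:
a product of two quadrics containing a toric variety can have, for suitable weights, a monomial times a square as its leading term.
Instead of the Segre varieties used there, we take a chain of binomial relations with fewer than~$2s$ auxiliary variables.
This lets one construction cover all dimensions and all $m$.

\section{Zero-cycles over valued fields}
\label{section:cycles}

Throughout this section fields have arbitrary characteristic, and $m$ is a positive integer.

\subsection{Preliminaries on the torsion order}

We write $A_0(X)$ for the group of zero-cycles of degree zero modulo rational equivalence.
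We need two standard facts, see~\cite[Section~1]{CL}.

\begin{lemma}\label{lemma:tor}
Let $X$ be a smooth projective geometrically integral variety over a field $K$.
\begin{enumerate}
\item The torsion order of $X_\Omega$ is the same for all algebraically closed fields $\Omega \supset K$.
\item If $e = \Tor(X_{\bar K})$ is finite, there is a finite extension $K'/K$ such that $X(K') \ne \emptyset$ and $e \cdot A_0(X_L) = 0$ for every field $L \supset K'$.
\end{enumerate}
\end{lemma}
\begin{proof}
A relation~\eqref{eq:diagonal} over $\bar K$ persists over $\Omega$.
A relation over $\Omega$ spreads out over a $\bar K$-variety and can be restricted to a general closed point.
This proves the first part.

For the second, choose $K'$ over which~\eqref{eq:diagonal} holds and $X$ has a point.
Let both sides of~\eqref{eq:diagonal} act on~$A_0(X_L)$ as correspondences from the second factor to the first.
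The left side acts as $e$.
The right side acts as zero, because a zero-cycle on a smooth variety can be moved off $D$.
\end{proof}

\subsection{Valuations and iterated residues}

By a {\sf valued field} we mean a field $E$ with a valuation $\nu \colon E^\times \to \Gamma$,
where $\Gamma$ is a finitely generated totally ordered abelian group, and with a chosen element~$t \in E^\times$ such that
\begin{equation*}
\tau := \nu(t) > 0.
\end{equation*}
As usual, $\nu(0) = \infty$.
The group $\bar\Gamma = \Gamma/(\Gamma \cap \Q\tau)$ is free abelian, and we denote by $\bar\nu \colon E^\times \to \bar\Gamma$ the induced map.
For $z = (z_1,\dots,z_s) \in (E^\times)^s$ we put
\begin{equation*}
\omega(z) := \bar\nu(z_1) \wedge \dots \wedge \bar\nu(z_s) \in \textstyle\bigwedge^s \bar\Gamma,
\end{equation*}
and for $\beta \in \Z^s$ we write $z^\beta$ for the corresponding Laurent monomial.

\begin{lemma}\label{lemma:omega}
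In this notation the following statements hold.
\begin{enumerate}
\item If $\nu(z^\beta) = 0$ for some $\beta \ne 0$, then $\omega(z) = 0$.
\item If $\beta_1,\dots,\beta_r$ is a part of a basis of $\Z^s$ and $\nu(z^{\beta_a}) \in m_a\Gamma + \Z\tau$ for all $a$, then $\omega(z)$ is divisible by~$m_1 \cdots m_r$.
\item If $\omega(z)$ is divisible by $m$, then so is $\theta \wedge \nu(z_1) \wedge \dots \wedge \nu(z_s) \in \bigwedge^{s+1}\Gamma$ for every $\theta \in \Gamma \cap \Q\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first case the elements $\bar\nu(z_i)$ are linearly dependent.
The second statement holds because a change of basis of $\Z^s$ changes $\omega(z)$ only by a sign.
The third holds because multiplication by $\theta$ on~$\bigwedge^s\Gamma$ factors through $\bigwedge^s\bar\Gamma$.
\end{proof}

A {\sf $\rho$-local field} is a field $L$ with a chain $L = L_\rho, L_{\rho-1}, \dots, L_0$, in which each $L_i$ with $i \ge 1$ is complete under a discrete valuation and has residue field $L_{i-1}$.
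The last field $L_0$ is arbitrary.
After a choice of uniformizers, the composition of these valuations is a valuation $\nu_L \colon L^\times \to \Z^\rho$, where $\Z^\rho$ is ordered lexicographically.
The composition of the tame symbols is a homomorphism $\partial_L \colon K^M_\rho(L) \to \Z$ on the Milnor $K$-group.
With the sign convention $\partial\{\pi,u_2,\dots,u_i\} = \{\bar u_2,\dots,\bar u_i\}$, induction on $\rho$ gives
\begin{equation}\label{eq:det}
\partial_L\{a_1,\dots,a_\rho\} = \det\big(\nu_L(a_1),\dots,\nu_L(a_\rho)\big).
\end{equation}
A finite extension $L'$ of $L$ is again $\rho$-local.
For any finite extension of complete discretely valued fields, the tame symbol of a norm is the norm of the tame symbol, see~\cite[Section~1.7]{Kato} or~\cite[Section~7.4]{GS}.
Therefore
\begin{equation}\label{eq:norm}
\partial_L \circ \Nm_{L'/L} = [L'_0 : L_0] \cdot \partial_{L'}.
\end{equation}

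Let $E$ be a function field in one variable over $L$.
A {\sf place} $Q$ of $E$ is a normalized discrete valuation~$\ord_Q$ trivial on $L$; its residue field $L(Q)$ is finite over $L$.
We denote by $\nu_Q \colon E^\times \to \Z^{\rho+1}$ the composition of $\ord_Q$ with $\nu_{L(Q)}$.

\begin{lemma}\label{lemma:reciprocity}
For any $a_0,\dots,a_\rho \in E^\times$ we have
\begin{equation*}
\sum_Q \, [L(Q)_0 : L_0] \cdot \det\big(\nu_Q(a_0),\dots,\nu_Q(a_\rho)\big) = 0.
\end{equation*}
\end{lemma}
\begin{proof}
The reciprocity law in Milnor $K$-theory says that the finite sum $\sum_Q \Nm_{L(Q)/L}\partial_Q\{a_0,\dots,a_\rho\}$ vanishes in $K^M_\rho(L)$,
where $\partial_Q$ is the tame symbol of $\ord_Q$; see~\cite{Sus} or~\cite[Proposition~2.2]{Rost}.
We apply $\partial_L$ and use~\eqref{eq:norm}.
The composition $\partial_{L(Q)} \circ \partial_Q$ is the determinant of the values of $\nu_Q$, as in~\eqref{eq:det}.
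\end{proof}

\subsection{An invariant of zero-cycles}

Until the end of this section $K$ is a complete discretely valued field with ring of integers $\cO$ and uniformizer $t$.
A valued field {\sf over $K$} is a valued field $E \supset K$ whose chosen element is $t$ and whose valuation is nonnegative on $\cO$.

\begin{theorem}\label{theorem:criterion}
Let $X$ be a smooth projective geometrically integral variety over $K$ and $V \subset X$ an affine open subset.
Let $\psi_1,\dots,\psi_l$ be generators of the $K$-algebra $K[V]$, and let $z_1,\dots,z_s \in K[V]^\times$, where~$s \ge 1$.
Assume the following.
\begin{enumerate}
\item[(a)] If $E$ is a valued field over $K$ and a point $P \in V(E)$ satisfies $\nu(\psi_j(P)) \ge 0$ for all $j$,
then either~$\nu(\psi_j(P)) \ge \tau$ for all $j$, or $\omega(z(P))$ is divisible by $m$.
\item[(b)] For every extension $L/K$ of complete discretely valued fields and all $u_1,\dots,u_s \in \cO_L^\times$,
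there is a point $P \in V(L)$ with $z_i(P) = u_i$ for all $i$ and $\psi_j(P) \in t^2\cO_L$ for all $j$.
\end{enumerate}
Then $\Tor(X_{\bar K})$ is divisible by $m$.
\end{theorem}
\begin{proof}
We may assume that $e = \Tor(X_{\bar K})$ is finite.
Let $K'$ be as in Lemma~\ref{lemma:tor}, with uniformizer $\pi$ and residue field $\kappa$.
Choose a complete discretely valued extension $L$ of $K'$ with the same uniformizer and with residue field
\begin{equation*}
\kappa((\bar\gamma_1))\cdots((\bar\gamma_l))((\bar u_1))\cdots((\bar u_s));
\end{equation*}
it exists by~\cite[Theorem~29.1]{Mat}.
Lift the variables to units $\gamma_j, u_i \in \cO_L^\times$.
The field $L$ is $\rho$-local for~$\rho = 1 + l + s$.
The values of $\nu_L$ on $\pi$, $\gamma_j$, $u_i$ form a basis of $\Z^\rho$, and
\begin{equation}\label{eq:gamma}
0 < \nu_L(\gamma_j) < \nu_L(t).
\end{equation}
Since $\nu_L$ vanishes on the units of $\cO_{K'}$, it makes $L$ a valued field over $K$.

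We call a closed point $P \in X_L$ {\sf inner} if $P \in V_L$ and $\nu_{L(P)}(\psi_j(P)) \ge \nu_{L(P)}(t)$ for all $j$.
For an inner point we put
\begin{equation*}
\Phi(P) := \partial_L \Nm_{L(P)/L}\{\pi,\gamma_1,\dots,\gamma_l,z_1(P),\dots,z_s(P)\} \in \Z.
\end{equation*}
For all other closed points we put $\Phi(P) = 0$, and we extend $\Phi$ to zero-cycles by linearity.
We claim that
\begin{equation}\label{eq:claim}
\Phi(\Div f) \equiv 0 \pmod m
\end{equation}
for every integral curve $C \subset X_L$ and every $f \in L(C)^\times$.

This is clear if $C$ has no inner points, so assume it has one.
Then the generic point of $C$ lies in $V_L$.
By~\eqref{eq:gamma} the functions $1 + \psi_j$ and $\gamma_j + \psi_j$ do not vanish at an inner point, so we can define
\begin{equation*}
h_j := \frac{\gamma_j + \psi_j}{1 + \psi_j} \in L(C)^\times.
\end{equation*}
We apply Lemma~\ref{lemma:reciprocity} to the $\rho + 1$ functions
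\begin{equation*}
f,\ \pi,\ h_1,\ \dots,\ h_l,\ z_1,\ \dots,\ z_s.
\end{equation*}
Let $Q$ be a place of $L(C)$, and $P_Q \in C$ its center.
The valuation $\nu_Q$ makes $L(C)$ a valued field over $K$, and the generic point of $C$ is a point of $V$ over this field.
By~(a), at least one of three cases occurs.

In the first case $\nu_Q(\psi_j) < 0$ for some $j$.
Then $\nu_Q(h_j) = 0$ by~\eqref{eq:gamma}, so the contribution of $Q$ to the sum is zero.

In the second case $\omega(z)$ is divisible by $m$.
Then the contribution of $Q$ is divisible by $m$, by Lemma~\ref{lemma:omega}(3) with $\theta = \nu_Q(\pi)$.

In the third case $\nu_Q(\psi_j) \ge \nu_Q(t)$ for all $j$.
This happens if and only if $P_Q$ is inner.
Indeed, these inequalities give $\ord_Q(\psi_j) \ge 0$, hence $P_Q \in V_L$ because the $\psi_j$ generate $K[V]$;
and for $P_Q \in V_L$ they are equivalent to the inequalities defining an inner point.
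In this case $\nu_Q(h_j) = \nu_Q(\gamma_j)$ by~\eqref{eq:gamma}, and $\ord_Q$ vanishes on $\pi$, $\gamma_j$, and $z_i$.
Expanding the determinant and using~\eqref{eq:det} and~\eqref{eq:norm}, we find that the contribution of $Q$ equals
\begin{equation*}
\ord_Q(f) \cdot \partial_L \Nm_{L(Q)/L}\{\pi,\gamma_1,\dots,\gamma_l,z_1(P_Q),\dots,z_s(P_Q)\}.
\end{equation*}
The symbol here comes from $L(P_Q)$, so this is $\ord_Q(f)\,[L(Q) : L(P_Q)]\,\Phi(P_Q)$.

Since $\Div f = \sum_Q \ord_Q(f)\,[L(Q):L(P_Q)]\,P_Q$, the places with inner center contribute exactly $\Phi(\Div f)$.
All other places contribute multiples of $m$.
This proves~\eqref{eq:claim}, so $\Phi$ induces a homomorphism
\begin{equation*}
\CH_0(X_L) \to \Z/m.
\end{equation*}

Now let $P \in V(L)$ be the point provided by~(b) for the units $u_i$ chosen above.
It is inner, and~$\Phi(P) = \pm 1$ by~\eqref{eq:det}.
Let $P_0 \in X(K')$.
Either $P_0$ is not inner, or $\nu_L(z_1(P_0))$ is a multiple of~$\nu_L(\pi)$; in both cases $\Phi(P_0) = 0$.
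The cycle $e(P - P_0)$ is rationally trivial by the choice of $K'$, hence $m$ divides $e$.
\end{proof}

\subsection{Separating systems}

We now turn the assumptions of Theorem~\ref{theorem:criterion} into a property of polynomials that does not refer to a base field or to an ambient variety.

Consider the affine space with coordinates $x_1,\dots,x_N$, the first $s \ge 1$ of which are also denoted by~$z_1,\dots,z_s$.
For a valued field $E$ and an integer $R$ we define the {\sf box}
\begin{equation*}
\cB_R(E) := \{ x \in E^N \mid \nu(x_j) \ge -R\tau \text{ for all $j$, and } \nu(z_i) \le R\tau \text{ for all $i$} \}.
\end{equation*}
We say that $F_1,\dots,F_r \in \Z[t^{\pm1}][x_1,\dots,x_N]$ form an {\sf $m$-separating system} if there are integers $R \ge 2$ and~$c \ge 1$ with the following two properties.
\begin{enumerate}
\item[(S1)] If $E$ is a valued field and $x \in \cB_R(E)$ satisfies $\nu(F_a(x)) \ge c\tau$ for all $a$, then either $x \in \cB_{R-1}(E)$, or $\omega(z)$ is divisible by $m$.
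\item[(S2)] There is a morphism $\sigma \colon \G_{\mathrm m}^s \times \A^r \to \A^N$, $(z,y) \mapsto \sigma(z,y)$, defined over $\Z$ and preserving the coordinates $z_i$,
such that each $F_a \circ \sigma$ lies in $\Z[t,z^{\pm1},y]$ and is congruent modulo $t$ to the product of~$y_a - 1$ and a monomial in $z$ and $y$.
\end{enumerate}

\begin{proposition}\label{proposition:transfer}
Let $F_1,\dots,F_r$ be an $m$-separating system in $N$ variables with constants $R$ and $c$, and let $d_a \ge \deg F_a$.
Let $\cY \subset \P^M_\cO$ be a closed subscheme containing the zero section of the affine chart with coordinates $\xi_1,\dots,\xi_M$,
and assume that the map $(\xi_1,\dots,\xi_N)$ from $\cY \cap \A^M_\cO$ to $\A^N_\cO$ is \'etale along this section.
For arbitrary $G_a \in \cO[\xi_1,\dots,\xi_M]$ of degree at most $d_a$, let $X \subset \cY_K$ be cut out by the homogenizations in degrees $d_a$ of the polynomials
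\begin{equation}\label{eq:perturbed}
F_a(t^{-R-2}\xi_1,\dots,t^{-R-2}\xi_N) + t^c\,G_a(\xi_1,\dots,\xi_M),
\qquad 1 \le a \le r.
\end{equation}
If $X$ is smooth and geometrically integral, then $\Tor(X_{\bar K})$ is divisible by $m$.
\end{proposition}
\begin{proof}
Let $o$ be the origin of the special fiber.
The quotient of the local ring $\cO_{\cY,o}$ by the ideal~$(\xi_1,\dots,\xi_N)$ is a local ring of an \'etale $\cO$-scheme and admits a retraction onto $\cO$, so it equals $\cO$.
Thus
\begin{equation}\label{eq:ideal}
\xi_j \in (\xi_1,\dots,\xi_N)\,\cO_{\cY,o}
\qquad\text{for all $j$}.
\end{equation}
Put $x_j = t^{-R-2}\xi_j$ for $j \le N$, and let $V \subset X \cap \A^M_K$ be the open subset where $z_1 \cdots z_s \ne 0$.
The algebra~$K[V]$ is generated by the functions
\begin{equation*}
t^R x_j \quad (j \le N),
\qquad
t^R z_i^{-1} \quad (i \le s),
\qquad
t^{-1}\xi_j \quad (j > N).
\end{equation*}
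We take them for $\psi_1,\dots,\psi_l$ and check the assumptions of Theorem~\ref{theorem:criterion}.

Suppose all these functions have nonnegative valuation at a point of $V(E)$.
Then $x \in \cB_R(E)$.
Moreover, $\nu(\xi_j) \ge 2\tau$ for $j \le N$ and $\nu(\xi_j) \ge \tau$ for $j > N$, so the point defines a homomorphism from~$\cO_{\cY,o}$ to the valuation ring of $E$.
By~\eqref{eq:ideal} we obtain $\nu(t^{-1}\xi_j) \ge \tau$ for $j > N$.
The vanishing of~\eqref{eq:perturbed} gives $\nu(F_a(x)) \ge c\tau$.
So by~(S1) either $\omega(z)$ is divisible by $m$, or the remaining generators also have valuation at least $\tau$.
This proves~(a).

Let $L$ and $u = (u_1,\dots,u_s)$ be as in~(b).
Let $Z$ be the fiber product of $\cY \cap \A^M_\cO \to \A^N_\cO$ and the map
\begin{equation*}
\A^r_{\cO_L} \to \A^N_\cO,
\qquad
y \mapsto t^{R+2}\sigma(u,y).
\end{equation*}
The pair consisting of $o$ and $y = (1,\dots,1)$ is a rational point of the special fiber of $Z$, and $Z$ is \'etale over~$\A^r_{\cO_L}$ at this point.
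On $Z$ the polynomials~\eqref{eq:perturbed} become the regular functions $F_a(\sigma(u,y)) + t^cG_a(\xi)$.
By~(S2), their restrictions to the special fiber are, near our point, unit multiples of $y_a - 1$.
Hence their zero locus is \'etale over $\cO_L$ at this point, and Hensel's lemma lifts the point to an $\cO_L$-point of the zero locus.
The lift has $z_i = u_i$ and $x_j \in \cO_L$, and by~\eqref{eq:ideal} it has $\xi_j \in t^{R+2}\cO_L$ for all $j$.
Since $R \ge 2$, this proves~(b).
\end{proof}

\section{Separating systems of small degree}
\label{section:equations}

Both constructions below rest on two observations.
First, if the valuation of a finite sum is greater than the least valuation of its terms, then this least valuation is attained at least twice.
We call the terms attaining it {\sf minimal}.
Second, the ratio of two distinct squarefree monomials in the $z_i$ is $z^\beta$ with~$\beta$ primitive, since $\beta$ has an entry equal to $\pm1$.

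\subsection{A diagonal system}

We begin with the simpler construction, in which monomial coefficients are written into the equations directly.

\begin{proposition}\label{proposition:diagonal}
Let $m_1,\dots,m_r \ge 2$ and $N \ge 4r^2 + 9r$.
There is an $(m_1 \cdots m_r)$-separating system~$F_1,\dots,F_r$ in $N$ variables with $\deg F_a \le 2m_a + 2$.
\end{proposition}
\begin{proof}
Write $N = 2rq + k$ with $r \le k < 3r$, so that $q \ge 2r + 4$, and put $s = rq$.
We name the variables
\begin{equation*}
z_1,\dots,z_s,\qquad z'_1,\dots,z'_s,\qquad y_1,\dots,y_k,
\end{equation*}
and split $z_1,\dots,z_s$ into $r$ blocks of size $q$.
Let $f_1,\dots,f_{s+k}$ be the polynomials
\begin{equation*}
t^{-8}(z_iz'_i - 1) \quad (1 \le i \le s),
\qquad
ty_j \quad (1 \le j \le k).
\end{equation*}
We have $\binom{q}{2} - rq = q(q - 1 - 2r)/2 \ge 3r > k$.
So for each $a$ we can choose distinct squarefree quadratic monomials $\mu_{a,1},\dots,\mu_{a,s+k}$ in the variables of the $a$-th block.
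We also choose a variable $\zeta_a$ in this block, and put
\begin{equation*}
F_a := y_a^{m_a-1}(y_a - 1) + \sum_{i=1}^s \big(t\zeta_a z_i^{m_a} + t\zeta_a (z'_i)^{m_a}\big) + \sum_{j=1}^{s+k} \mu_{a,j}f_j^{m_a}.
\end{equation*}
We regard $F_a$ as a sum of $1 + 2s + (s+k)$ terms, and call the $2s$ terms in the middle {\sf outer}.
The degree bound is clear.
For~(S2) we substitute $z'_i = z_i^{-1}$ for all $i$, and $y_j = 0$ for $j > r$.

Let us check~(S1) with $R = 3$ and $c = 3\max(m_a) + 5$.
Let $x \in \cB_3(E)$ satisfy $\nu(F_a(x)) \ge c\tau$ for all $a$, and fix $a$.
The term $t\zeta_az_1^{m_a}$ has valuation at most $(3m_a + 4)\tau < c\tau$, so $F_a$ has at least two minimal terms.

Suppose that the minimal valuation is at least $-(3m_a + 2)\tau$.
Since $\nu(\mu_{a,j}) \le 6\tau$, we then have $m_a\nu(f_j) \ge -(3m_a+8)\tau$, so $\nu(f_j) \ge -7\tau$.
This gives $\nu(z_iz'_i - 1) > 0$, and therefore
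\begin{equation}\label{eq:inverse}
\nu(z'_i) = -\nu(z_i)
\qquad\text{for all $i$}.
\end{equation}
We distinguish three cases.

Assume that the first term is minimal and $\nu(y_a) \ge 0$.
Then all terms have nonnegative valuation, so~\eqref{eq:inverse} holds, and the outer terms give
\begin{equation*}
m_a|\nu(z_i)| \le \tau + \nu(\zeta_a)
\qquad\text{for all $i$}.
\end{equation*}
Taking $z_i = \zeta_a$ we get $|\nu(\zeta_a)| \le \tau$, and then $|\nu(z_i)| \le \tau$ for all $i$.
So $\nu(\mu_{a,j}) \le 2\tau$, whence $\nu(f_j) \ge -\tau$ for all $j$, and the variables $y_j$ have valuation at least $-2\tau$.
Thus $x \in \cB_2(E)$.

Assume that two outer terms are minimal.
Outer terms have valuation at least $-(3m_a+2)\tau$, so~\eqref{eq:inverse} holds again.
The equality of the two valuations then reads $\nu(z^\beta) = 0$ with $\beta \ne 0$, and $\omega(z) = 0$ by Lemma~\ref{lemma:omega}(1).

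In the remaining case at most one minimal term is outer, and if the first term is minimal, then~$\nu(y_a) < 0$ and its valuation is $m_a\nu(y_a)$.
So two of the distinct squarefree monomials $1,\zeta_a,\mu_{a,1},\dots,\mu_{a,s+k}$ have the same valuation modulo $m_a\Gamma + \Z\tau$.
Their ratio is $z^{\beta_a}$, where $\beta_a$ is primitive and supported in the $a$-th block.

If one of the first two cases occurs for some $a$, we are done.
Otherwise we obtain vectors $\beta_1,\dots,\beta_r$ forming a part of a basis of $\Z^s$, and Lemma~\ref{lemma:omega}(2) applies.
\end{proof}

\subsection{A chain of binomials}

The coefficients $\mu_{a,j}$ above cost two units of degree.
To avoid this loss we impose each quadratic relation through two binomials, whose ratio is the desired monomial modulo the relations imposed before.

Let $s \ge 2$.
Besides $z_1,\dots,z_s$ we take {\sf auxiliary variables} $p_2,\dots,p_{s-1}$ and $w_2,\dots,w_{s-2}$, and we put~$p_0 = 1$ and $p_1 = z_1$.
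We order the auxiliary variables as
\begin{equation*}
p_2,\ w_2,\ p_3,\ w_3,\ \dots,\ w_{s-2},\ p_{s-1}.
\end{equation*}
Their number is $g = 2s - 5$ if $s \ge 3$, and $g = 0$ if $s = 2$.
To the $j$-th of them we attach two binomials~$A_j$, $B_j$ and a monomial $\mu_j$ by the following table, in which $2 \le i \le s-2$.
\begin{equation*}
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c}
\text{variable} & A_j & B_j & \mu_j \\ \hline
p_2 & p_2 - p_1z_2 & p_2 - p_1z_2 & 1 \\
w_i & w_i - z_iz_{i+1} & p_{i-1}w_i - p_iz_{i+1} & z_1 \cdots z_{i-1} \\
p_{i+1} & p_{i+1} - p_iz_{i+1} & z_ip_{i+1} - p_iw_i & z_i
\end{array}
\end{equation*}

\begin{lemma}\label{lemma:binomials}
Modulo the ideal $(A_1,\dots,A_j)$, each of the first $j$ auxiliary variables is congruent to a squarefree monomial, namely $p_i \equiv z_1 \cdots z_i$ and $w_i \equiv z_iz_{i+1}$.
Moreover,
\begin{equation*}
B_j - \mu_jA_j \in (A_1,\dots,A_{j-1}).
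\end{equation*}
\end{lemma}
\begin{proof}
The first statement follows by induction.
The second follows from the first and the identities
\begin{align*}
p_{i-1}w_i - p_iz_{i+1} &= p_{i-1}(w_i - z_iz_{i+1}) - z_{i+1}(p_i - p_{i-1}z_i),\\
z_ip_{i+1} - p_iw_i &= z_i(p_{i+1} - p_iz_{i+1}) - p_i(w_i - z_iz_{i+1}).\qedhere
\end{align*}
\end{proof}

We add one more variable $y$, and $k$ variables $v_1,\dots,v_k$, where $0 \le k \le 2$ if $s \ge 3$ and $0 \le k \le 1$ if~$s = 2$.
The total number of variables is $N = 3 + k$ for $s = 2$, and $N = 3s - 4 + k$ for $s \ge 3$.
So every~$N \ge 3$ occurs.
Omitting the terms with $v_i$ for $i > k$, we put
\begin{equation*}
H := p_{s-1}z_s\,y^{m-1}(y-1) + p_{s-2}v_1^m + z_{s-1}v_2^m + t\Big(p_{s-1} + z_s + p_{s-1}z_s\sum_{i=1}^s z_i\Big).
\end{equation*}
Write $\Pi = z_1 \cdots z_s$.
By Lemma~\ref{lemma:binomials}, modulo $(A_1,\dots,A_g)$ the polynomial $H$ is congruent to
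\begin{equation}\label{eq:hbar}
\bar H = \Pi\,y^{m-1}(y-1) + z_1 \cdots z_{s-2}\,v_1^m + z_{s-1}v_2^m + t\,z_1 \cdots z_{s-1} + t\,z_s + \sum_{i=1}^s t\,\Pi z_i.
\end{equation}
We call $\mu_1,\dots,\mu_g$, $\Pi$, and the coefficients of $v_1^m,\dots,v_k^m$ in~\eqref{eq:hbar} the {\sf diagonal monomials}.
We call~$z_1 \cdots z_{s-1}$, $z_s$, and $\Pi z_1,\dots,\Pi z_s$ the {\sf outer monomials}.
The outer monomials are pairwise distinct.

\begin{lemma}\label{lemma:primitive}
The ratio of a diagonal monomial and any other member of these two lists is $z^\beta$ with $\beta$ primitive.
\end{lemma}
\begin{proof}
For $s \ge 3$ and $k = 2$ the diagonal monomials are
\begin{equation*}
z_1 \cdots z_i \quad (0 \le i \le s-2),
\qquad
z_i \quad (2 \le i \le s-1),
\qquad
\Pi,
\end{equation*}
each occurring once.
For smaller $k$ they form a part of this list, and for $s = 2$ they form a part of the list~$1,\Pi$.
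Together with $z_1 \cdots z_{s-1}$ and $z_s$ they are pairwise distinct squarefree monomials.
It remains to compare them with $\Pi z_i$.
The ratio of $\Pi z_i$ and $\Pi$ is $z_i$.
Any other diagonal monomial omits at least two variables, so it omits some $z_j$ with $j \ne i$, and the $j$-th entry of $\beta$ is $\pm1$.
\end{proof}

\subsection{An equation of degree $2m$}

For a positive integer $b$ we put
\begin{equation}\label{eq:f}
F := H + \sum_{j=1}^g t^{-(g+1-j)bm}A_j^{m-1}B_j.
\end{equation}
If $m \ge 2$, then $\deg H = m + 2 \le 2m$, so $\deg F \le 2m$.

\begin{example}
For $m = 2$ and $N = 4$ there are no auxiliary variables, and we get the quartic
\begin{equation*}
F = z_1z_2\,y(y-1) + v_1^2 + t(z_1 + z_2)(1 + z_1z_2).
\end{equation*}
\end{example}

\begin{proposition}\label{proposition:2m}
Let $m \ge 2$ and $N \ge 3$.
For $b$ large enough, the polynomial~\eqref{eq:f} forms an $m$-separating system in $N$ variables.
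\end{proposition}
\begin{proof}
For~(S2) we replace the auxiliary variables by the monomials of Lemma~\ref{lemma:binomials} and put $v_i = 0$.
All the $A_j$ vanish, and $F$ becomes $\Pi\,y^{m-1}(y-1)$ plus a multiple of $t$.

We check~(S1) with $R = 2s + 1$.
By Lemma~\ref{lemma:binomials} there are polynomials $T_{ij} \in \Z[t,x]$, independent of~$b$, such that
\begin{equation*}
B_j = \mu_jA_j + \sum_{i<j}T_{ij}A_i,
\qquad
H = \bar H + \sum_{i \le g}T_{i,g+1}A_i.
\end{equation*}
Put $D_j = t^{-(g+1-j)b}A_j$ for $j \le g$, and $D_{g+1} = 1$.
Then
\begin{equation}\label{eq:expansion}
F = \Big(\bar H + \sum_{j=1}^g \mu_jD_j^m\Big) + \sum_{1 \le i < j \le g+1} t^{(j-i)b}\,T_{ij}D_iD_j^{m-1}.
\end{equation}
By the {\sf principal terms} we mean the terms $\mu_jD_j^m$ and the summands of~\eqref{eq:hbar}, with $\Pi\,y^{m-1}(y-1)$ counted as one term.

Let us fix the constants.
For each auxiliary variable, choose an expression of its difference with the corresponding monomial as a combination of the $A_j$ with coefficients in $\Z[x]$.
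There is a positive integer~$C$, independent of $b$ and of the valued field $E$, such that on $\cB_R(E)$ these coefficients and all the~$T_{ij}$ have valuation at least $-C\tau$,
while $tz_s$ and all the $\mu_j$ have valuation at most $C\tau$.
We take
\begin{equation*}
b > 2C
\qquad\text{and}\qquad
c > C.
\end{equation*}

Let $x \in \cB_R(E)$ satisfy $\nu(F(x)) \ge c\tau$, and put
\begin{equation*}
\delta := \min_{1 \le j \le g+1}\nu(D_j) \le 0.
\end{equation*}
Some principal term has valuation at most $m\delta + C\tau$: we can take $\mu_jD_j^m$ if $\delta = \nu(D_j)$ with $j \le g$, and~$tz_s$ otherwise.
On the other hand, $F(x)$ has valuation greater than $m\delta + C\tau$.
So does each term of the last sum in~\eqref{eq:expansion}, its valuation being at least $m\delta + (b - C)\tau$.
Hence the sum of the principal terms has valuation greater than $m\delta + C\tau$, and at least two of them are minimal.

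Assume first that $\Pi\,y^{m-1}(y-1)$ is minimal and $\nu(y) \ge 0$.
Then every principal term has valuation at least $\nu(\Pi)$.
For the terms with outer monomials this means
\begin{equation*}
\nu(z_s) \le \tau,
\qquad
\nu(z_1 \cdots z_{s-1}) \le \tau,
\qquad
\nu(z_i) \ge -\tau \quad\text{for all $i$}.
\end{equation*}
So every squarefree monomial $\mu$ in the $z_i$ satisfies
\begin{equation}\label{eq:squarefree}
-s\tau \le \nu(\mu) = \nu(\Pi) - \nu(\Pi/\mu) \le (s+2)\tau \le 2s\tau.
\end{equation}
For the other principal terms we deduce that $m\nu(v_i)$ and $m\nu(D_j)$ are at least $-4s\tau$.
Therefore
\begin{equation*}
\nu(v_i) \ge -2s\tau
\qquad\text{and}\qquad
\nu(A_j) \ge (b - 2s)\tau.
\end{equation*}
Each auxiliary variable thus differs from a squarefree monomial by an element of valuation at least $(b - 2s - C)\tau \ge -2s\tau$.
By~\eqref{eq:squarefree}, all coordinates of $x$ have valuation at least $-2s\tau$, and $\nu(z_i) \le 2s\tau$.
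In other words, $x \in \cB_{R-1}(E)$.

Assume now that we are not in this case, and choose two minimal principal terms.
If both come from outer monomials, then $\nu(z^\beta) = 0$ for some $\beta \ne 0$, and $\omega(z) = 0$ by Lemma~\ref{lemma:omega}(1).
Otherwise at least one of them comes from a diagonal monomial.
If $\Pi\,y^{m-1}(y-1)$ is among the two, then $\nu(y) < 0$, so its valuation is $\nu(\Pi) + m\nu(y)$.
Thus each of the two terms has, modulo $m\Gamma + \Z\tau$, the same valuation as its diagonal or outer monomial.
By Lemma~\ref{lemma:primitive} we get $\nu(z^\beta) \in m\Gamma + \Z\tau$ with $\beta$ primitive, and $\omega(z)$ is divisible by $m$ by Lemma~\ref{lemma:omega}(2).
\end{proof}

\begin{remark}
The sum over $j$ in~\eqref{eq:f} vanishes to order $m$ along the nonlinear variety $A_1 = \dots = A_g = 0$.
A polynomial of degree less than $2m$ with this property would vanish on all secant lines of that variety.
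This is why the construction stops at degree $2m$, and in particular says nothing about cubics.
\end{remark}

\subsection{Proofs of the theorems}

The passage from separating systems to very general equations is the same in both cases.

\begin{lemma}\label{lemma:general}
Let $Y \subset \P^M$ be a smooth projective variety of dimension $N > r$ over an algebraically closed field $\kk$,
and $X$ a very general intersection of $Y$ with hypersurfaces of degrees $d_1,\dots,d_r$.
If there is an $m$-separating system $F_1,\dots,F_r$ in $N$ variables with $\deg F_a \le d_a$, then $\Tor(X)$ is divisible by $m$.
\end{lemma}
\begin{proof}
By assumption, $Y$ comes from a variety $Y_0$ over a subfield $\kk_0 \subset \kk$ over which the coefficients of the~$r$ equations are algebraically independent.
We may assume that $\kk_0$ is algebraically closed.
Then $X$ is a base change of the generic intersection $X_\eta$ of $Y_0$ with hypersurfaces of degrees $d_1,\dots,d_r$.
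The variety~$X_\eta$ is smooth and geometrically integral by Bertini's theorems.

Choose coordinates over $\kk_0$ such that $Y_0$ contains the origin of an affine chart and $\xi_1,\dots,\xi_N$ are local parameters on $Y_0$ there.
Let $G_a$ be the polynomial of degree $d_a$ in $\xi_1,\dots,\xi_M$ with indeterminate coefficients, and let $\kappa$ be the field generated over $\kk_0$ by the coefficients of $G_1,\dots,G_r$.
Put $K = \kappa((t))$ and $\cY = Y_0 \times_{\kk_0} \kappa[[t]]$.
The coefficients of the polynomials~\eqref{eq:perturbed} are algebraically independent over $\kk_0(t)$, hence over $\kk_0$.
So the variety $X' \subset \cY_K$ that they define is another base change of $X_\eta$.
By Proposition~\ref{proposition:transfer} the number $\Tor(X'_{\bar K})$ is divisible by $m$, and by Lemma~\ref{lemma:tor}(1) it equals $\Tor(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:main}}]
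For each $m$ with $2 \le m \le d/2$ we combine Proposition~\ref{proposition:2m} with Lemma~\ref{lemma:general}.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:product}}]
Fix a prime $\ell$, and let $m_a$ be the largest power of $\ell$ not exceeding $\lfloor d_a/2 \rfloor - 1$.
We have to show that $m_1 \cdots m_r$ divides $\Tor(X)$.
If $m_a = 1$ for some $a$, we replace $Y$ by its intersection with the $a$-th hypersurface.
This lowers both $\dim Y$ and $r$ by one and preserves the assumptions.
So we may assume that $r \ge 1$ and that all $m_a \ge 2$.
Since $2m_a + 2 \le d_a$, Proposition~\ref{proposition:diagonal} and Lemma~\ref{lemma:general} apply.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:global}}]
For the integers $m$ with $2 \le m \le d/2$ choose distinct non-archimedean places of the global field, with completions $K_m$.
Take $M = N = n+1$, let $\cY$ be the projective space, and let~$F$ be the polynomial of Proposition~\ref{proposition:2m}.
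As $G_1$ varies, the polynomials~\eqref{eq:perturbed} fill a nonempty open subset of the space of polynomials of degree at most $d$ over $K_m$.
Those whose homogenization defines a smooth hypersurface still form a nonempty open subset $U_m$.
By weak approximation there is a polynomial over the global field that lies in all the $U_m$.
It defines a smooth hypersurface, whose torsion order over the algebraic closure is divisible by every $m \le d/2$ by Proposition~\ref{proposition:transfer} and Lemma~\ref{lemma:tor}(1).
\end{proof}

\begin{thebibliography}{BBPZ26}

\bibitem[BR21]{BR}
R.~Beheshti, E.~Riedl,
\emph{Linear subspaces of hypersurfaces},
Duke Math. J. \textbf{170} (2021).

\bibitem[BBPZ26]{BBPZ}
C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka, Z.~Zhang,
\emph{Stable irrationality of quartic hypersurfaces},
arXiv:2611.15702.

\bibitem[CL17]{CL}
A.~Chatzistamatiou, M.~Levine,
\emph{Torsion orders of complete intersections},
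Algebra Number Theory \textbf{11} (2017), 1779--1835.

\bibitem[CTI81]{CTI}
J.-L.~Colliot-Th\'el\`ene, F.~Ischebeck,
\emph{L'\'equivalence rationnelle sur les cycles de dimension z\'ero des vari\'et\'es alg\'ebriques r\'eelles},
C. R. Acad. Sci. Paris \textbf{292} (1981), 723--725.

\bibitem[GS06]{GS}
P.~Gille, T.~Szamuely,
\emph{Central simple algebras and Galois cohomology},
Cambridge University Press, 2006.

\bibitem[HMP98]{HMP}
J.~Harris, B.~Mazur, R.~Pandharipande,
\emph{Hypersurfaces of low degree},
Duke Math. J. \textbf{95} (1998), 125--160.

\bibitem[Hot26]{Hot}
J.~Hotchkiss,
\emph{The rationality problem for hypersurfaces of degree at least five},
arXiv:2610.10509.

\bibitem[Kat80]{Kato}
K.~Kato,
\emph{A generalization of local class field theory by using $K$-groups. II},
J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{27} (1980), 603--683.

\bibitem[LS24]{LS}
J.~Lange, S.~Schreieder,
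\emph{On the rationality problem for low degree hypersurfaces},
arXiv:2409.12834.

\bibitem[LZ25]{LZ}
J.~Lange, G.~Zhang,
\emph{Torsion order and irrationality of complete intersections},
arXiv:2510.24258.

\bibitem[LX26]{LX}
J.~Liang, S.~Xu,
\emph{Decompositions of the diagonal of complete intersections in products of projective spaces},
arXiv:2611.18966.

\bibitem[Mat86]{Mat}
H.~Matsumura,
\emph{Commutative ring theory},
Cambridge University Press, 1986.

\bibitem[Mer08]{Mer}
A.~Merkurjev,
\emph{Unramified elements in cycle modules},
J. London Math. Soc. \textbf{78} (2008), 51--64.

\bibitem[Roi80]{Roi}
A.~A.~Roitman,
\emph{Rational equivalence of zero-dimensional cycles},
Mat. Zametki \textbf{28} (1980), 85--90.

\bibitem[Ros96]{Rost}
M.~Rost,
\emph{Chow groups with coefficients},
Doc. Math. \textbf{1} (1996), 319--393.

\bibitem[Sch19]{Sch19}
S.~Schreieder,
\emph{Stably irrational hypersurfaces of small slopes},
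J. Amer. Math. Soc. \textbf{32} (2019), 1171--1199.

\bibitem[Sch21]{Sch21}
S.~Schreieder,
\emph{Torsion orders of Fano hypersurfaces},
Algebra Number Theory \textbf{15} (2021), 241--270.

\bibitem[Sus79]{Sus}
A.~A.~Suslin,
\emph{Reciprocity laws and the stable rank of rings of polynomials},
Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979), 1394--1429.

\end{thebibliography}

\end{document}
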